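\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\OC}{\mathcal O\mathbb C}
\newcommand{\ho}{\mathfrak o}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tG}{\widetilde G}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rk}{\operatorname{rank}}
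\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[Torsion in the cohomology of Shimura varieties]{On the torsion in the cohomology of compact Shimura varieties in large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cohomology of a fixed compact Shimura variety of Hodge type, with simply connected derived group, with coefficients in a lattice $M_k$ of highest weight $k\lambda$, where $\lambda$ is regular. We prove that in every degree, and for every choice of lattices, the logarithm of the order of the torsion is $o(k\rk M_k)$. Thus the exponential growth found by Marshall and M\"uller for hyperbolic $3$-manifolds does not occur for these spaces. We also show that the torsion is killed by $(Ck)!$, and we obtain a power saving for the cohomology of every Serre weight outside the middle degree.
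\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an anisotropic semisimple group over $\Q$, let $S$ be the symmetric space of $G(\R)$, and let $\Gamma\subset G(\Q)$ be a torsion free arithmetic group. A $\Gamma$-stable lattice $M$ in a rational representation of $G$ gives a local system $\cM$ on the closed manifold $X=\Gamma\backslash S$. We are concerned with the size of $H^j(X,\cM)_{\tors}$ when $X$ is fixed and the representation grows. Fix a dominant weight $\lambda$. Let $V_k$ be the irreducible rational representation whose complexification has a constituent of highest weight $k\lambda$, and let $M_k\subset V_k$ be a $\Gamma$-stable lattice. For the usual choices of lattices, Hadamard's inequality gives
\begin{equation}\label{trivial}
\log|H^j(X,\cM_k)_{\tors}|\ll k\rk M_k .
\end{equation}

Let $\delta(G)$ be the difference of the absolute ranks of $G(\R)$ and of a maximal compact subgroup. The conjecture of Bergeron and Venkatesh \cite{BV}, which concerns growth in the level, suggests that the order of magnitude in \eqref{trivial} is attained only if $\delta(G)=1$. Marshall and M\"uller \cite{MM} proved that it is attained for certain arithmetic hyperbolic $3$-manifolds, and found the constant. M\"uller and Pfaff \cite{MP} obtained lower bounds of this order for further groups with $\delta(G)=1$. These results rest on analytic torsion, which only sees an alternating sum over the degrees. They give no upper bound in a single degree when $\delta(G)=0$. In this paper we prove the expected upper bound, in all degrees, for compact Shimura varieties.

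We say that $G$ is of \emph{Hodge type} if it is simply connected and is the derived group of a Shimura datum of Hodge type. By \cite[2.3.10]{De}, this includes the simply connected groups of Hermitian type whose $\Q$-simple factors are noncompact over $\R$ and of type $A$, $B$, $C$ or $D^\R$. Examples are the norm one groups of quaternion algebras over totally real fields, the special unitary groups over division algebras with CM centre, and the spin groups of signature $(n,2)$. From now on $G$ is anisotropic and of Hodge type. Let $d=\dim_\C X$, and let $N$ be the number of positive roots of $G_\C$.

A \emph{lattice of type $(a,m)$} is a $\Gamma$-stable lattice in an irreducible rational representation of $G$ whose highest weights $\mu$ satisfy $a\le\langle\mu,\alpha^\vee\rangle\le m$ for all simple roots $\alpha$. Its rank is $O(m^N)$. Throughout, $a$ is a positive integer depending only on $G$, which is defined in section \ref{shim}. Our main result is the following.

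\begin{theo}\label{main}
As $m\to\infty$ we have, for all $j$ and uniformly over all lattices $M$ of type $(a,m)$,
\[
\log|H^j(X,\cM)_{\tors}|=o(m^{N+1}).
\]
In particular, if $\lambda$ is regular, then for all $j$ and every choice of the lattices $M_k$,
\begin{equation}\label{limit}
\lim_{k\to\infty}\frac{\log|H^j(X,\cM_k)_{\tors}|}{k\rk M_k}=0 .
\end{equation}
\end{theo}

We deduce this from three estimates. The first one bounds the exponent of the torsion at all primes at once, including those of bad reduction.

\begin{theo}\label{exponent}
There is an integer $C$ such that, for all lattices $M$ of type $(a,m)$ and all $j$, the group $H^j(X,\cM)_{\tors}$ is killed by $(Cm)!$. For $j\ne d$ the group $H^j(X,\cM)$ is finite.
\end{theo}

The second one bounds the number of generators. The dimension of a simple $\overline\F_p[G(\F_p)]$-module can be as large as $p^N$, so it saves a factor $p$ over the trivial bound.

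\begin{theo}\label{generators}
There is a constant $C$ such that, for almost all primes $p$, all simple $\overline\F_p[G(\F_p)]$-modules $\sigma$ and all $j\neq d$,
\[
\dim H^j(X,\sigma)\le Cp^{N-1}.
\]
Moreover, $\dim H^j(X,\cM/p)\le C(m+p)^N/p$ for all lattices $M$ of type $(0,m)$.
\end{theo}

The third one treats a single prime.

\begin{theo}\label{fixed}
For every prime $p$ there is a constant $C_p$ such that, for all lattices $M$ of type $(a,m)$ and all $j$,
\[
\log|H^j(X,\cM)_{\tors}\otimes\Z_p|\le C_p\,m^N .
\]
\end{theo}

This order of magnitude is sharp, because $H^{2d}(X,\cM)$ maps onto $M/pM$ whenever $\Gamma$ acts trivially on $M/pM$. Theorem \ref{main} also gives examples in every odd dimension $\ge5$ in which the exponential growth takes place in a single degree.

\begin{cor}\label{product}
Let $Z$ be one of the hyperbolic $3$-manifolds of \cite{MM}, and let $\mathcal N_{2k}$ be the local system given by a stable lattice in $S^{2k}(\C^2)$. If $\lambda$ is regular, then
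\[
\lim_{k\to\infty}\frac{\log|H^j(Z\times X,\mathcal N_{2k}\boxtimes\cM_k)|}{k^2\rk M_k}
=\begin{cases}\frac2\pi\vol(Z)\,|\chi(X)|,& j=d+2,\\ 0,& j\ne d+2.\end{cases}
\]
\end{cor}

We do not treat singular $\lambda$ or noncompact $X$, and we obtain no rate of convergence in \eqref{limit}. Our method says nothing about irreducible lattices with $\delta(G)>0$.

The closest earlier result is the theorem of Lan and Suh \cite{LS}. For compact Shimura varieties of PEL type and sufficiently regular weights, they show that there is no $p$-torsion if $p$ is a prime of good reduction which is large compared with the weight. This leaves out all primes $p\ll m$, and these are the subject of the present paper. Caraiani and Scholze \cite{CS} proved vanishing theorems after localization at generic maximal ideals of the Hecke algebra. These do not bound the remaining part of the cohomology. Lan and Pan \cite{LP} recently used a Kodaira type theorem of Bhatt to prove a vanishing theorem for rational completed cohomology in regular infinitesimal weights. Theorem \ref{exponent} is an integral statement of a similar kind which is uniform in $p$. The de Rham cohomology of Serre weights, which we use for Theorem \ref{generators}, has been studied by Ortiz \cite{Or}.

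To prove Theorem \ref{exponent}, we compare Betti cohomology with the cohomology of a Higgs complex, up to denominators of $p$-adic valuation $O(m/p)$. Ramanujam's derivation \cite{Ra} of the Akizuki--Nakano theorem from the weak Lefschetz theorem then gives a vanishing theorem with such denominators. We remove the twist by a line bundle in this theorem by shifting the weight, an idea which we take from \cite{LS}.

For Theorem \ref{generators} we pass to de Rham cohomology in characteristic $p$ and regard the de Rham complex as a linear complex by means of Frobenius. After twisting it by a \emph{fixed} ample line bundle, its cohomology vanishes above the middle degree. The untwisted cohomology in these degrees is therefore controlled by a fixed divisor, and the drop in dimension saves a factor $p$.

For Theorem \ref{fixed} we let the Iwasawa algebra act by differential operators of infinite order on the flag variety. This point of view is due to Ardakov and Wadsley \cite{AW}, and Fu \cite{Fu} used related methods to bound Betti numbers in the weight aspect. We need a refinement from ranks to elementary divisors.

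Section \ref{shim} fixes the geometric setting. In section \ref{denom} we estimate the denominators that occur in the representation theory of $G$. Sections \ref{secexp}, \ref{secgen} and \ref{secfix} contain the proofs of Theorems \ref{exponent}, \ref{generators} and \ref{fixed}. They are combined in section \ref{secmain}.

\section{Shimura varieties and local systems}\label{shim}

We begin with two reductions. The kernel of restriction to a subgroup of finite index of $\Gamma$ is killed by the index and is generated by $O(\rk M)$ elements. So in all four theorems we may replace $\Gamma$ by such a subgroup. Secondly, Poincar\'e duality shows that
\begin{equation}\label{duality}
H^j(X,\cM)_{\tors}\ \text{ is dual to }\ H^{2d+1-j}(X,\cM^\vee)_{\tors},
\end{equation}
and $M^\vee$ has the same type as $M$. We also note that an irreducible rational representation of $G$ is a sum of a bounded number of absolutely irreducible ones.

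Let $\tG$ be the group of a Shimura datum of Hodge type with derived group $G$. Fix a connected component $X_0$ of its Shimura variety at a neat level. We may assume that $X$ is a finite \'etale cover of $X_0$. Then $X$ is a smooth projective variety over a number field $E$, which we enlarge when necessary, and it carries a polarized abelian scheme $A$. Let $T$ be the direct sum of the representation of $\tG$ that gives $H^1(A)$ and of its dual. Every weight of $G$ of norm $O(m)$ extends to a weight of $\tG$ of norm $O(m)$. The monoid of dominant weights is finitely generated. Hence the irreducible representation $V_\lambda$ of $\tG$ with highest weight $\lambda=O(m)$ is a summand of $T^{\otimes n}$ for some $n=O(m)$.

We assume that $\tG$ splits over $E$. Let $L$ be the centralizer of a Hodge cocharacter, and let $\fn\subset\fg$ be the abelian subalgebra that lowers the Hodge degree. It has dimension $d$. We choose the positive roots so that they include those of $\fn$. A representation $V$ of $\tG$ gives a filtered flat bundle $\cV$ on $X$. There is an $L$-torsor on $X$, which attaches a vector bundle $[W]$ to each representation $W$ of $L$, such that $\gr\cV=[V]$ and $\Omega^1_X=[\fn^\vee]$. The graded connection is a Higgs field $\theta$ on $[V]$, and its Higgs complex is attached to the Lie algebra cochain complex:
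\begin{equation}\label{higgs}
([V]\otimes\Omega_X^\bullet,\theta)=[C^\bullet(\fn,V)] .
\end{equation}

Choose a very ample power of the canonical bundle of $X_0$ and a chain of smooth hyperplane sections. By pulling back to $X$, we get an ample line bundle $\cA=[\nu]$, where $\nu$ is a character of $L$, and smooth varieties
\[
X=Y_d\supset Y_{d-1}\supset\dots\supset Y_0,\qquad \cO_{Y_e}(Y_{e-1})=\cA|_{Y_e}.
\]
We let $a$ be the maximum of $|\langle\nu,\alpha^\vee\rangle|$ over all roots $\alpha$. It does not depend on $\Gamma$.

We also need a finite cover of $X$ on which the $L$-torsor reduces to a Borel subgroup. Consider the bundle of Borel reductions over $X$. A general member of a sufficiently ample linear system on it is smooth. It contains no positive dimensional irreducible component of a fibre, since each such component imposes more than $d$ conditions. By repeating this step we obtain a smooth variety $X'$, finite and flat over $X$, with the required property. Every weight $\mu$ gives a line bundle $\cL_\mu$ on $X'$. The pullback of $[W]$ is filtered by the $\cL_\mu$, where $\mu$ runs over the weights of $W$.

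All these objects spread out over $\cO_E[1/n_0]$ for some $n_0$. We call $p$ \emph{good} if $p\nmid n_0$, and we allow ourselves to enlarge $n_0$ finitely many times. Thus a good prime is odd, unramified in $E$, and prime to the degrees of $X'\to X$ and of the polarization. At a good prime the groups are reductive, the varieties are smooth, and the model of $X$ is finite \'etale over the canonical model of \cite{Ki}. By strong approximation, the closure of $\Gamma$ in $G(\Q_p)$ is open for every $p$ and equals $G(\Z_p)$ for good $p$.

\section{Lattices and denominators}\label{denom}

Let $p$ be any prime. Fix an embedding $\overline\Q\subset\C_p$, let $\ho$ be the ring of integers of $\C_p$, and put $\varpi=\zeta_p-1$. In this section and the next, \emph{all constants are independent of $p$, of $m$, and of the weights and lattices}. A linear map between $\C_p$-vector spaces with given $\ho$-lattices is called \emph{moderate} if it becomes integral after multiplication by $\varpi^{Cm}$. An $\ho$-module is called \emph{negligible} if it is killed by $\varpi^{Cm}$.

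Since $v_p(n!)\le n/(p-1)=v_p(\varpi^n)$, the number $1/n!$ is moderate for $n=O(m)$. So is $n^{-O(m)}$ for a fixed integer $n$. There are only finitely many bad primes, so at a bad prime it suffices to prove bounds $p^{Cm}$ with $C$ depending on $p$.

Let $R$ be one of the groups $G$, $\tG$, $L$, with its split model over $\ho$. A \emph{standard lattice} is an $R(\ho)$-stable lattice in a representation whose weights are $O(m)$.

\begin{lem}\label{projectors}
With respect to standard lattices the following hold.

\noindent
{\rm 1)} The projections onto isotypic components are moderate. Every subrepresentation is the image of a moderate equivariant projection.

\noindent
{\rm 2)} Between two isomorphic irreducible representations there is a moderate isomorphism with moderate inverse.
\end{lem}

\begin{proof}
Let $\mu=O(m)$ be dominant. In integral coordinates on the weight lattice put
\[
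q_0(\eta)=\prod_i\prod_{0<|k|\le Cm}\Bigl(1-\frac{\eta_i-\mu_i}{k}\Bigr),
\qquad q(\eta)=\sum_w q_0(w\cdot\eta),
\]
where $w$ runs over the Weyl group of $R$ and acts by the dot action. If $C$ is large, then on the weights under consideration $q$ is the characteristic function of the orbit of $\mu$. It has degree $O(m)$ and moderate coefficients. Let $z$ be the central element of the enveloping algebra that corresponds to $q$ under the Harish-Chandra isomorphism. The graded ring of Weyl invariant polynomials over $\Z$ is finitely generated, and each generator corresponds to a central element with a fixed denominator. Hence $\varpi^{Cm}z$ lies in the enveloping algebra over $\ho$, after enlarging $C$. Since $z$ acts as the projection onto the $\mu$-isotypic component, this projection is moderate.

Apply this to the trivial component of a space of linear maps. It follows that the equivariant part $\phi^\natural$ of a moderate map $\phi$ is moderate. If $\phi$ is an integral linear projection onto a subrepresentation, then $\phi^\natural$ is an equivariant projection onto it. This proves 1).

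For 2), let $\iota\colon W\to W'$ be the isomorphism that matches primitive highest weight vectors $v$ and $v'$. Choose an integral map $\phi$ of rank one with $\phi(v)=v'$. Taking the trace of $\iota^{-1}\phi$ shows that $\iota=(\dim W)\phi^\natural$. So $\iota$ is moderate, and by symmetry so is $\iota^{-1}$.
\end{proof}

Write $W_\mu$ for the irreducible representation of $L$ with highest weight $\mu$. By Kostant's theorem \cite{Ko},
\begin{equation}\label{kostant}
C^\bullet(\fn,V_\lambda)=\bigoplus_w W_{w\cdot\lambda}[-\ell(w)]\ \oplus\ C',
\end{equation}
where $w$ runs over the minimal length representatives for the cosets of the Weyl group of $L$. The complex $C'$ is acyclic and contains none of the representations $W_{w\cdot\lambda}$.

\begin{lem}\label{homotopy}
If $\lambda=O(m)$, then $C'$ has a moderate $L$-equivariant contracting homotopy.
\end{lem}

\begin{proof}
Let $\Lambda\subset V_\lambda$ be a standard lattice. Let $z$ be the central element attached above to $\tG$ and $\lambda$, and let $z_L$ be its Harish-Chandra projection to the enveloping algebra of $L$. Then $z$ acts on $V_\lambda$ as the identity, and $z_L$ acts on \eqref{kostant} as the projection with kernel $C'$. Choose $\beta=\varpi^{Cm}$ such that $\beta z$ is integral. Then $\beta z_L$ is integral as well.

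The elements $\beta z$ and $\beta z_L$ act in the same way on $H^*(\fn,\Lambda)$. This is the theorem of Casselman and Osborne \cite{CO}, and its proof by dimension shifting works over $\ho$: both elements define endomorphisms of a universal $\delta$-functor on modules over the enveloping algebra, and they agree in degree zero. So for every integral cocycle $c\in C'$ we have $\beta c=\partial b$ with $b$ integral. We may replace $b$ by $(1-z_L)b\in C'$. Doing this for a basis of the integral cocycles gives a moderate linear contraction of $C'$. Its equivariant part is the required homotopy.
\end{proof}

\begin{lem}\label{lattices}
Let $M$ be a lattice of type $(0,m)$. There is a $G(\ho)$-stable lattice $\Lambda$ with $\varpi^{Cm}\Lambda\subset M\otimes\ho\subset\Lambda$.
\end{lem}

\begin{proof}
For a matrix coefficient $\phi$ put $\|\phi\|=\sup_{G(\ho)}|\phi|$. It suffices to show that
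\begin{equation}\label{remez}
\|\phi\|\le|\varpi|^{-Cm}\sup\nolimits_\Gamma|\phi|,
\end{equation}
for then we can take the span of $G(\ho)M$. By Mahler's expansion, a polynomial $Q$ of degree $k$ in $r$ variables satisfies
\begin{equation}\label{mahler}
\sup\nolimits_{\ho^r}|Q|\le|\varpi|^{-k}\sup\nolimits_{\Z_p^r}|Q| .
\end{equation}

Let $p$ be good. Then $G$ has opposite Borel subgroups over $\Z_p$. Their unipotent radicals are affine spaces via the exponential map, and they generate $G$. So multiplication of a bounded number of them gives a map $\mathbb A^r_{\Z_p}\to G$ which is dominant on the special fibre. The pullback of $\phi$ is a polynomial of degree $O(m)$ whose supremum on $\ho^r$ is $\|\phi\|$. Thus \eqref{remez} follows from \eqref{mahler}.

Let $p$ be bad. Choose a basis $X_i$ of $\fg(\Q_p)$ so small that $\exp(\sum t_iX_i)$ lies in the closure of $\Gamma$ for $t\in\Z_p^r$, and in $G(\ho)$ for $|t|\le p^2$. Put $\psi(t)=\phi(\exp\sum t_iX_i)$. The Taylor coefficients of $\psi$ of degree $k$ are bounded by $p^{-2k}\|\phi\|$. Truncating at degree $k$ and using \eqref{mahler}, we get
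\[
\sup\nolimits_{\ho^r}|\psi|\le p^k\max\bigl(\sup\nolimits_\Gamma|\phi|,\ p^{-2k}\|\phi\|\bigr).
\]
On the big cell of $G_{\C_p}$, the function $\phi$ is a Laurent polynomial of degree $O(m)$ with Gauss norm $\|\phi\|$. The image of $\ho^r$ contains a fixed polydisc in this cell. Hence $\|\phi\|\le p^{cm}\sup_{\ho^r}|\psi|$ for some integer $c$. Taking $k=cm+1$ gives \eqref{remez}.
\end{proof}

\section{Bounds for the exponent}\label{secexp}

Let $Y=Y_e$, regarded as a rigid space over $\C_p$. We use the pro-\'etale site and the period sheaves of \cite{Sc}. Put $\OC=\gr^0\cO\mathbb B_{\dR}$. We identify the other graded pieces with $\OC$ by means of Fontaine's element $\xi=([\epsilon]-1)/([\epsilon^{1/p}]-1)$. The connection then induces an $\hO$-linear derivation $\Theta\colon\OC\to\OC\otimes\Omega^1_Y$.

We recall the local structure from \cite[Lemma 4.5 and \S6]{Sc}. Let $U\subset Y$ be a small affinoid with toric coordinates $t_1,\dots,t_e$. Let $\widetilde U$ be the affinoid perfectoid cover obtained by extracting all $p$-power roots of the $t_i$, and let $\gamma_1,\dots,\gamma_e$ be the standard generators of its Galois group. Put $x_i=(1-[t_i^\flat]/t_i)/\xi$. Over $\widetilde U$ we have
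\begin{equation}\label{local}
\OC=\hO[x_1,\dots,x_e],\qquad \Theta x_i=d\log t_i,\qquad \gamma_jx_i=x_i-\delta_{ij}\varpi .
\end{equation}
Moreover, up to $\varpi^C$,
\begin{equation}\label{decomp}
\hO^+(\widetilde U)=\widehat{\bigoplus}_{s}\ \cO^+(U)\,t^s,\qquad s\in(\Z[1/p]\cap[0,1))^e .
\end{equation}
For good $p$ we only use affine open subsets of the formal model and coordinates that are \'etale on the model. Then \eqref{decomp} holds exactly.

Next we fix integral structures. Extend the model of $X$ to a flat projective model over $\cO_E$, on which $\cA$ and the graded pieces of $[T]$ extend to vector bundles. Let $\Omega^{j,+}\subset\Omega_Y^j$ be the $\cO^+$-span of the forms $df_1\wedge\dots\wedge df_j$, where the $f_i$ are local functions on the model. After rescaling the graded pieces of $[T]$ at the bad primes, we may assume that $\theta$ is integral.

Let $\cB_1\subset\OC$ be the $\hO^+$-span of $1$ and of the elements $(f-\tilde f)/\xi$, where $f$ is a local function on the model and $\tilde f\in\mathbb A_{\inf}$ is a lift of $f$. Let $\cB_k$ be the span of the products of $k$ sections of $\cB_1$. Then $\Theta\cB_k\subset\cB_{k-1}\Omega^{1,+}$. Modulo $\hO^+$, the map $f\mapsto(f-\tilde f)/\xi$ is a derivation. It follows that for good $p$ the sheaf $\cB_k$ consists of the polynomials of degree $\le k$ in the $x_i$ with coefficients in $\hO^+$. For bad $p$ it follows that $\cB_1$ is locally finitely generated, so the same description holds up to $\varpi^{Ck}$. All these lattices are compatible with restriction from $Y_e$ to $Y_{e-1}$.

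Let $\bT$ be the $\Z_p$-local system given by $H^1(A)$ and its dual. The graded de Rham comparison theorem \cite[Theorem 8.8]{Sc} gives an isomorphism
\[
\kappa\colon[T]\otimes\OC\longrightarrow\bT\otimes\OC,\qquad
\Theta\kappa(h)=\kappa(\theta h)\quad\text{for }h\in[T].
\]
It respects Hodge tensors (\cite{Bl}, see \cite[\S2.3]{CS}). Hence $\kappa^{\otimes n}$ commutes with the $\tG$-endomorphisms of $T^{\otimes n}$.

\begin{lem}\label{period}
In integral bases, the entries of $\kappa$ and $\kappa^{-1}$ lie in $\varpi^{-C}\cB_1$.
\end{lem}

\begin{proof}
The Hodge degrees of $H^1(A)$ are $0$ and $1$. So on $H^1(A)$ the entries of $\kappa$ lie in $\cB_1[1/p]$, and for bad $p$ they are bounded by quasi-compactness. For good $p$ the comparison map is induced by the period pairing $T_pA\times H^1_{\dR}(A)\to\cO\mathbb A_{\rm cris}$, which is obtained by applying the Dieudonn\'e functor to the maps $\Q_p/\Z_p\to A[p^\infty]$; see \cite[\S6]{Fa}. This pairing is integral and respects the filtrations. The first two graded pieces of $\cO\mathbb A_{\rm cris}$ are $\hO^+$ and $\xi\cB_1$. So the entries lie in $\cB_1$.

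The polarization identifies the dual of $H^1(A)$ with a Tate twist of $H^1(A)$. The twist divides the entries by the image of $\log[\epsilon]/\xi$, which is $\varpi$ up to a unit. This proves the claim for $\kappa$. Since $T$ is self-dual, $\kappa^{-1}$ is the transpose of $\kappa$.
\end{proof}

Fix a finite affinoid cover of $X$ on which the lattices in $[T]$ and $\cA$ are free, and whose finite intersections meet each $Y_e$ in small affinoids as above. Let $V$ be a subrepresentation of $T^{\otimes n}$ with $n=O(m)$. We give $V$ and $[V]$ the induced lattices, and write $\Lambda$ for the lattice in $V$. Let $D_Y(V)$ be the total \v Cech complex of the integral sections of $([V]\otimes\Omega^\bullet_Y,\theta)$. Define $D_Y(V,\cA^{-1})$ in the same way, with $[V]\otimes\cA^{-1}$ in place of $[V]$. We call a map of complexes an \emph{isogeny} if its cone has negligible cohomology.

\begin{prop}\label{comparison}
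The complexes $R\Gamma(Y(\C),\Lambda)$ and $D_Y(V)$ are connected by a chain of three isogenies, compatible with restriction from $Y_e$ to $Y_{e-1}$.
\end{prop}

\begin{proof}
The maps that we construct commute with the $\tG$-endomorphisms of $T^{\otimes n}$. By Lemma \ref{projectors} we may therefore assume that $V=T^{\otimes n}$. We write $\kappa$ for $\kappa^{\otimes n}$. Put
\[
\cP^j=\bT^{\otimes n}\otimes\cB_{n+d-j}\,\Omega^{j,+},
\]
with differential $\Theta$. By Lemma \ref{period} there are maps
\[
R\Gamma(Y(\C),\Lambda)\to R\Gamma(Y,\bT^{\otimes n}\otimes\hO^+)\to R\Gamma(Y,\cP^\bullet)
\xleftarrow{\ \varpi^{Cn}\kappa\ }D_Y(V).
\]
The first is an almost isomorphism, by the primitive comparison theorem \cite[Theorem 5.1]{Sc} and passage to the limit. The second is an isogeny by \eqref{local}, because the Poincar\'e lemma for polynomials of degree $\le n+d$ only requires division by $(n+d)!$.

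It suffices to check that the third map is an isogeny on each small affinoid $U$. There $R\Gamma(U,\cP^\bullet)$ is isogenous to the Koszul complex of the operators $\gamma_i-1$ on $\cP^\bullet(\widetilde U)$, since $\widetilde U$ is affinoid perfectoid. Put $P=(\bT^{\otimes n}\otimes\hO^+)(\widetilde U)$. The inclusion of the Koszul complex of $P$ into that of $\cP^\bullet(\widetilde U)$ is an isogeny, and it has an explicit moderate retraction. For $e=1$ the retraction is
\[
f\mapsto f(0),\qquad (g,\,f\,d\log t)\mapsto g(0)+\gamma\int_{-\varpi}^0 f(x)\,dx
\]
in degrees $0$ and $1$. In general one applies these formulas to one variable after the other.

Let $H$ be the lattice in $[V](U)$, and write $\theta=\sum\theta_i\,d\log t_i$. The $\theta_i$ are commuting nilpotent operators. We may assume that they preserve $H$, after a further rescaling of the graded pieces of $[T]$ if $p$ is bad. Let $\kappa_0$ be the value of $\kappa$ at $x=0$. The relation $\Theta\kappa=\kappa\theta$ gives $\kappa(h)=\kappa_0(e^{\sum x_i\theta_i}h)$. Since $\kappa(h)$ is invariant under $\gamma_i$, it follows that
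\[
\gamma_i\kappa_0(h)=\kappa_0(e^{\varpi\theta_i}h).
\]
By Lemma \ref{period} and \eqref{decomp}, $\kappa_0$ identifies $P$ with $\widehat\bigoplus_sHt^s$ up to $\varpi^{Cm}$.

If $s_i\neq0$, then $\gamma_i-1$ acts on $Ht^s$ as $\zeta e^{\varpi\theta_i}-1$, where $\zeta\ne1$ is a $p$-power root of unity. Since $\varpi^{k-1}/k!$ is integral and $\zeta-1$ divides $\varpi$, this operator is $\zeta-1$ times a unipotent automorphism of $H$. So the cohomology of the sum of the terms with $s\ne0$ is killed by $\varpi$.

For $s=0$ we have $\gamma_i-1=u_i\theta_i$, where $u_i=(e^{\varpi\theta_i}-1)/\theta_i$ is $\varpi$ times a unipotent automorphism of $H$. The composite of $\kappa$ with the retraction lands in the summand $s=0$. Up to sign, it sends $h\bigwedge_{i\in I}d\log t_i$ to $\prod_{i\in I}u_i\,h$ in the component $I$ of the Koszul complex. This map is injective, and its cokernel in that summand is killed by $\varpi^e$. Hence the third map is an isogeny.
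\end{proof}

We call a complex $K$ \emph{$e$-acyclic} if $H^i(K\otimes^{\mathbb L}\C_p/\ho)$ is negligible for $i<e$. This property is invariant under isogenies.

\begin{prop}\label{kodaira}
The complex $D_{Y_e}(V,\cA^{-1})$ is $e$-acyclic.
\end{prop}

\begin{proof}
This is clear for $e=0$. Let $e>0$, and put $Y=Y_e$ and $Y'=Y_{e-1}$. The variety $Y\setminus Y'$ is smooth and affine. So the relative cohomology of $(Y(\C),Y'(\C))$ with coefficients in any local system vanishes in degrees $<e$. By Proposition \ref{comparison}, the homotopy fibre $K$ of $D_Y(V)\to D_{Y'}(V)$ is $e$-acyclic.

The restriction $\Omega^j_Y\to\Omega^j_{Y'}$ is surjective, and there is an exact sequence
\[
0\to\Omega^j_Y\otimes\cA^{-1}\to\ker(\Omega^j_Y\to\Omega^j_{Y'})\to\Omega^{j-1}_{Y'}\otimes\cA^{-1}\to0 .
\]
For good $p$ these statements hold for integral sections on our affinoids. For bad $p$ they hold up to a fixed power of $p$, by the open mapping theorem. They remain true after tensoring with the free lattice in $[T^{\otimes n}]$, and they are compatible with $\theta$. Up to isogeny we therefore have a distinguished triangle
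\[
D_Y(V,\cA^{-1})\to K\to D_{Y'}(V,\cA^{-1})[-1].
\]
The last term is $e$-acyclic by induction. Hence so is the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponent}]
A moderate $L$-equivariant map between the spaces $T^{\otimes n}\otimes\bigwedge^j\fn^\vee$, or their twists by $\nu^{-1}$, induces a moderate map of the associated bundles. Indeed, the $L$-torsor has \'etale local sections that match the lattices in $T$, $\fn^\vee$ and $\nu$ with those in the bundles. They do so exactly for good $p$, and up to a fixed power of $p$ for bad $p$.

Let $\lambda=O(m)$ be a weight of $\tG$ with $\langle\lambda,\alpha^\vee\rangle\ge a$ for all simple $\alpha$. By \eqref{higgs} and Lemmas \ref{projectors} and \ref{homotopy}, $D_X(V_\lambda)$ is isogenous to the sum of the \v Cech complexes of the bundles $[W_{w\cdot\lambda}]$, shifted by $\ell(w)$. By the choice of $a$, the weight $\lambda'=\lambda+w^{-1}\nu$ is dominant, and
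\[
W_{w\cdot\lambda}\cong W_{w\cdot\lambda'}\otimes\nu^{-1}.
\]
By Lemma \ref{projectors}, the summand indexed by $w$ is therefore, up to isogeny, a direct summand of $D_X(V_{\lambda'},\cA^{-1})$. So $D_X(V_\lambda)$ is $d$-acyclic by Proposition \ref{kodaira}.

Now Proposition \ref{comparison} and Lemmas \ref{projectors} and \ref{lattices} show that $R\Gamma(X,\cM)\otimes\ho$ is $d$-acyclic for every $M$ of type $(a,m)$. By the universal coefficient theorem, $H^j(X,\cM)$ is finite for $j<d$, and $H^j(X,\cM)_{\tors}\otimes\ho$ is killed by $\varpi^{Cm}$ for $j\le d$. Thus a cyclic summand $\Z/p^r$ of one of these groups satisfies
\[
r\le\lfloor Cm/(p-1)\rfloor\le v_p\bigl((2Cm)!\bigr).
\]
The constant does not depend on $p$. This proves the theorem for $j\le d$, and the other degrees follow by Poincar\'e duality.
\end{proof}

\section{Bounds for the number of generators}\label{secgen}

In this section $p$ is a good prime, $\overline X$ is the special fibre of $X$ over $\overline\F_p$, and constants are independent of $p$. A representation $V$ of the algebraic group $\tG_{\F_p}$ gives an $\F_p$-local system on $X$ and a flat bundle $\cV$ on $\overline X$. The following inequality is a known consequence of prismatic cohomology. It requires no bound on the weights of $V$.

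\begin{lem}\label{semicont}
We have $\dim H^j(X,V)\le\dim H^j_{\dR}(\overline X,\cV)$.
\end{lem}

\begin{proof}
By \cite{IKY} there is an exact tensor functor from representations of $\tG_{\Z_p}$ to prismatic $F$-crystals on the formal model. Its \'etale realization is the usual local system, and its crystalline realization is the usual flat bundle. Write $V$ as a quotient of two lattices. This gives an $F$-crystal in perfect complexes which is a module over the structure sheaf modulo $p$. By \cite{GR}, its cohomology over $A_{\inf}$ is a perfect complex, which we may regard as a perfect complex over the valuation ring $A_{\inf}/p$. By the \'etale comparison and Frobenius isogeny theorems of \cite{GR}, its generic fibre is $R\Gamma(X,V)\otimes\C_p^\flat$. By the crystalline comparison theorem, its special fibre is $R\Gamma_{\dR}(\overline X,\cV)$, up to a Frobenius twist. The lemma follows by semicontinuity.
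\end{proof}

Let $F$ be the absolute Frobenius of $\overline X$. Then $\cK=F_*(\cV\otimes\Omega^\bullet)$ is a complex of vector bundles with linear differentials.

\begin{lem}\label{cartier}
In the derived category of $\overline X$, the complex $\cK$ is a successive extension of shifts of vector bundles whose direct sum is $[H^*(\fn,V)]$.
\end{lem}

\begin{proof}
The bundle $\cV$ has a horizontal conjugate filtration whose associated graded is $F^*[V]$ with its canonical connection. This structure is exact in $V$ and compatible with tensor products; it is the $\tG$-zip of \cite{Zh}. By Cartier's theorem, the spectral sequence of cohomology sheaves of the filtered complex $\cK$ has $E_1=[V]\otimes\Omega^\bullet$.

We claim that $d_1=\theta$, up to a fixed sign. For $H^1(A)$ this is Katz's theorem \cite[Theorem 3.2]{Ka}. Explicitly, let $\omega$ be a local section of the Hodge subbundle on a lifting, and let $\varphi$ be the crystalline Frobenius. Then $\varphi(\omega)/p$ lifts the horizontal section $F^*\omega$, and $\nabla(\varphi(\omega)/p)$ represents the inverse Cartier image of $\theta\omega$. The spectral sequence is multiplicative, so the claim holds for all $T^{\otimes n}$. It then holds for all $V$, since $V$ is a subquotient of a sum of such representations.

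By \eqref{higgs} we get $E_2=[H^*(\fn,V)]$. The d\'ecalage of the filtration has graded pieces quasi-isomorphic to the rows of $E_1$. Each row is a successive extension of its cohomology sheaves, and the lemma follows.
\end{proof}

\begin{prop}\label{derham}
Suppose that the weights of $V$ are $O(p)$. Then for $j>d$,
\[
\dim H^j_{\dR}(\overline X,\cV)\le Cp^{d-1}\dim H^*(\fn,V).
\]
\end{prop}

\begin{proof}
Let $W$ be a representation of $L$ over $\overline\F_p$ with weights $O(p)$. By means of the trace, $[W]$ is a direct summand of the direct image of its pullback to $X'$. This pullback is filtered by $\dim W$ line bundles $\cL_\mu$ with $\mu=O(p)$. If $b$ is a large constant, then $\cL_\mu\otimes\cA^{bp}$ is a product of at least $p$ line bundles from a fixed finite set of ample ones. Serre's vanishing theorem over $\cO_E[1/n_0]$ therefore gives, for almost all $p$,
\begin{equation}\label{serre}
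H^i(\overline X,[W]\otimes\cA^{bp})=0,\qquad i>0 .
\end{equation}
Fix such a $b$ and a divisor $D\in|\cA^b|$, and spread it out. The preimage of $D$ in $X'$ is a fixed projective scheme of relative dimension $d-1$. By the usual induction on the dimension, the cohomology of $\cL_\mu$ on its fibres has dimension $O((1+|\mu|)^{d-1})$. Hence
\begin{equation}\label{divisor}
\dim H^*(\overline D,[W])\le Cp^{d-1}\dim W .
\end{equation}

By the projection formula, $\cK\otimes\cA^b=F_*(\cV\otimes\Omega^\bullet\otimes\cA^{bp})$. By \eqref{serre} and the Hodge filtration, its terms have no higher cohomology. They lie in degrees $0,\dots,d$, so $H^j(\overline X,\cK\otimes\cA^b)=0$ for $j>d$. The exact sequence of complexes
\[
0\to\cK\to\cK\otimes\cA^b\to(\cK\otimes\cA^b)|_{\overline D}\to0
\]
now shows that $H^j_{\dR}(\overline X,\cV)$ is a quotient of $H^{j-1}(\overline D,\cK\otimes\cA^b)$. We bound the latter by Lemma \ref{cartier} and by \eqref{divisor} with $W=H^*(\fn,V)\otimes\nu^b$.
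\end{proof}

We need two facts about modular representations, for which we use the notation of \cite{Ja}. Let $G_1$ be the Frobenius kernel of $G$ over $\overline\F_p$. Its simple modules are the $L(\mu)$ with $\mu$ restricted, and they have dimension at most $p^N$. By Steinberg's theorem they are also the simple modules of $G(\F_p)$. The lengths of the projective indecomposable $G_1$-modules are bounded independently of $p$ (\cite{AJS}, \cite[\S6.1]{BN}). The same then holds for the baby Verma modules, which are quotients of them, and for their duals.

\begin{lem}\label{modular}
{\rm 1)} If $\mu$ is restricted, then $\dim H^*(\fn,L(\mu))\le Cp^{N-d}$.

\noindent
{\rm 2)} If $\lambda=O(m)$ is dominant, then the $G(\F_p)$-module $H^0(\lambda)$ has length at most $C(1+m/p)^N$.
\end{lem}

\begin{proof}
The first $d+1$ terms of a minimal projective resolution of $L(\mu)$ over $G_1$ have bounded length, and hence dimension $O(p^N)$. So they are free of rank $O(p^{N-d})$ over the restricted enveloping algebra $\overline\F_p[y_1,\dots,y_d]/(y_i^p)$ of $\fn$. The Lie algebra homology of $\fn$ with coefficients in this algebra has dimension $2^d$. Dimension shifting now bounds $H_i(\fn,L(\mu))\cong H^{d-i}(\fn,L(\mu))$ for $i\le d$. This proves 1).

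For 2), note that the elements of $H^0(\lambda)$ are polynomials of degree $O(m)$ on the big cell $\mathbb A^N_{\F_p}$ of the flag variety. Suppose first that $\lambda=O(p)$. Then $H^0(\lambda)$ embeds into the sections over the Frobenius preimage of an infinitesimal neighbourhood of the origin of bounded order. This space is filtered by a bounded number of dual baby Verma modules. So $H^0(\lambda)$ has bounded length over $G_1$.

A composition factor of $H^0(\lambda)$ over $G$ has the form $L(\mu_0)\otimes L(\mu_1)^{(1)}$, with $\mu_0$ restricted and $\mu_1$ bounded. As a $G(\F_p)$-module it is isomorphic to $L(\mu_0)\otimes L(\mu_1')$, where $\mu_1'$ is the image of $\mu_1$ under a diagram automorphism. This $G$-module is a quotient of a module filtered by $\dim L(\mu_1')$ baby Verma modules, so it has again bounded length over $G_1$. If $\mu_1\ne0$, the pairing of its highest weight with the sum of the positive coroots has dropped by at least $p-1$. After a bounded number of such steps only restricted weights remain. Thus $H^0(\lambda)$ has bounded length over $G(\F_p)$.

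Every principal series representation of $G(\F_p)$ is a quotient of some $H^0(\lambda)$ with $\lambda=O(p)$. Indeed, it is the space of sections, over the rational points of the flag variety, of a globally generated line bundle of restricted weight. In a fixed equivariant embedding into $\mathbb P^r$, the characteristic function of a rational point is given by a form of degree $(r+1)(p-1)$. Multiplying by these forms gives the surjection. So principal series representations have bounded length.

Now let $\lambda=O(m)$. A nonzero polynomial of degree $k$ cannot vanish to order greater than $k/p$ at every point of $\F_p^N$ \cite{DK}. Hence $H^0(\lambda)$ embeds into the space of jets of order $O(1+m/p)$ at the rational points of the flag variety. This space is filtered by $O((1+m/p)^N)$ principal series representations, which proves 2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{generators}]
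By Poincar\'e duality we may assume that $j>d$. Write $\sigma=L(\mu)$ and extend it to a representation of $\tG$ with weights $O(p)$. It is defined over an extension of $\F_p$ of degree at most $[E:\Q]$. Let $V$ be the underlying representation over $\F_p$. Then $V\otimes\overline\F_p$ is a sum of a bounded number of restricted simple modules, one of which is $\sigma$. Lemma \ref{semicont}, Proposition \ref{derham} and Lemma \ref{modular} give
\[
\dim H^j(X,\sigma)\ll p^{d-1}p^{N-d}=p^{N-1}.
\]
By the Brauer--Nesbitt theorem, $M\otimes\overline\F_p$ has the same composition factors over $\Gamma$ as a bounded sum of modules $H^0(\lambda)$ with $\lambda=O(m)$. The second assertion therefore follows from the first one and Lemma \ref{modular}.
\end{proof}

\section{Bounds at a fixed prime}\label{secfix}

In this section $p$ is an arbitrary fixed prime, and constants may depend on $p$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\pi$, and use the split model of $G$ over $\cO$. After passing to a subgroup of finite index, we may assume that the closure $K$ of $\Gamma$ is a uniform pro-$p$ group contained in $\exp(p^2\fg_\cO)$. The Iwasawa algebra $\Z_p[[K]]$ is then a noetherian domain \cite{La}, and it acts on $M\otimes\Z_p$.

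Let $z_1,\dots,z_N$ be coordinates on the big cell of the flag variety. Let $\widehat D$ be the $\pi$-adic completion of the Weyl algebra $\cO[z,\partial]$. For each weight $\lambda$, the Lie algebra $\fg_\cO$ acts on the sections of the corresponding line bundle by first order operators, which depend affinely on $\lambda$. This makes sense for all $\lambda$ in the $p$-adic completion of the weight lattice. The exponential series attaches to $g\in K$ an element $g_\lambda\in\widehat D$, which is continuous in $(g,\lambda)$ and acts by
\[
(g_\lambda\phi)(z)=j_\lambda(g,z)\,\phi(g^{-1}z).
\]
Here $j_\lambda(g,\cdot)$ is a unit of the Tate algebra $\cO\langle z\rangle$. For a measure $f$ on $K$ put $f_\lambda=\int_Kg_\lambda\,df(g)$.

The next lemma is a form of the main theorem of \cite{AW}. We give a direct proof, which works for all $p$.

\begin{lem}\label{faithful}
If $f\ne0$, then $f_\lambda\ne0$.
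\end{lem}

\begin{proof}
Let $J$ be the space of $\cO[1/p]$-valued measures $f$ such that
\begin{equation}\label{kernel}
\int_Kj_\lambda(g,z)\phi(g^{-1}z)\,df(g)=0
\end{equation}
for all polynomials $\phi$ and all $z\in\cO^N$. Polynomials are dense in the continuous functions on $\cO^N$. So \eqref{kernel} then holds for all continuous $\phi$.

Let $f\in J$, let $\chi$ be a locally constant function on $\cO^N$, and let $z_0\in\cO^N$. For $z$ near $z_0$ we have $\chi(g^{-1}z)=\chi(g^{-1}z_0)$ for all $g$. Apply \eqref{kernel} to $\chi\phi$, with $\phi$ a polynomial. It shows that the measure $\chi(g^{-1}z_0)f$ satisfies \eqref{kernel} for $z$ near $z_0$. The integral is an element of the Tate algebra, so it vanishes for all $z$. Thus $J$ is stable under multiplication by the functions $g\mapsto\chi(g^{-1}z_0)$.

Since $K$ is torsion free, it acts faithfully on the flag variety. So these functions separate the points of $K$, and they generate the algebra of all locally constant functions. Taking $\phi=1$ in \eqref{kernel}, we find that the measure $j_\lambda(g,0)f$ is zero. Hence $f=0$.
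\end{proof}

For a map $B$ between lattices, let $s_k(B)$ be the valuation of $\bigwedge^kB$. It is the sum of the $k$ smallest valuations of the elementary divisors of $B$.

\begin{prop}\label{divisors}
Let $0\ne f\in\Z_p[[K]]$. There is a constant $C$ with the following property. For every lattice $M$ of type $(0,m)$ and rank $R$ there is $t\le Cm^{N-1}$ such that
\[
s_{R-t}(f\,|\,M\otimes\Z_p)\le Cm^N .
\]
\end{prop}

\begin{proof}
We first show that the choice of lattice does not matter. There is an isomorphism $\bigwedge^{R-t}M\cong\det M\otimes\bigwedge^tM^\vee$. So if two lattices agree up to $p^{Cm}$, their $(R-t)$-th exterior powers agree up to a scalar and up to $p^{Cmt}$. The values of $s_{R-t}(f)$ then differ by $O(mt)$. By Lemmas \ref{projectors} and \ref{lattices}, it therefore suffices to treat the lattice $\Lambda=H^0(\lambda)_\cO$ with $\lambda=O(m)$. For every $n$, the module $\Lambda/\pi^n$ embeds into the polynomials of degree $\le k$ over $\cO/\pi^n$, where $k=O(m)$.

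By Lemma \ref{faithful} we can write $f_\lambda=\pi^bP$, where $P\in\widehat D$ has nonzero reduction $\overline P$. The pair $(b,\overline P)$ is locally constant in $\lambda$, so by compactness it takes only finitely many values. Let $r$ be the order of $\overline P$. After enlarging $\cO$ and making an affine change of coordinates, we may assume that the coefficient of $\partial_1^r$ in $\overline P$ does not vanish at $z=0$. Euclidean division by $\overline P$ and successive approximation then give
\[
\partial_1^r=QP+\sum_{i<r}Q_i(z,\partial_2,\dots,\partial_N)\,\partial_1^i
\]
in the $\pi$-adic completion of $\cO[[z]][\partial]$.

Let $\phi$ be a polynomial over $\cO/\pi^n$ with $P\phi=0$, and let $z_1^u\phi_u(z_2,\dots,z_N)$ be its lowest term in $z_1$. If $u\ge r$, we apply the identity above to $\phi$ and compare the coefficients of $z_1^{u-r}$. This gives
\[
u(u-1)\cdots(u-r+1)\,\phi_u=0 .
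\]
Filter the kernel of $P$ on $\Lambda/\pi^n$ by the order of vanishing in $z_1$. It follows that the length of this kernel is at most $(k+1)^{N-1}\bigl(rn+r\,v_\pi(k!)\bigr)$. Hence the valuations $v_i$ of the elementary divisors of $f$ on $\Lambda$ satisfy
\[
\sum_i\min(n,v_i)\ll nm^{N-1}+m^N .
\]
Take $n=m$. Then $O(m^{N-1})$ of the $v_i$ are at least $m$, and the sum of the others is $O(m^N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Triangulate $X$. The coboundary map into degree $j$ is given by a fixed matrix $B$ over $\Z[\Gamma]$, and $H^j(X,\cM)_{\tors}$ is the torsion of the cokernel of $B$ acting on the $M$-valued cochains. We must show that the sum of the valuations of the nonzero elementary divisors of this map is $O(m^N)$.

Let $r$ be the rank of $B$ over the skew field of fractions of $\Z_p[[K]]$. After clearing denominators, we find square matrices $B_1,B_2$ over $\Z_p[[K]]$, invertible over the skew field, and an element $f\ne0$ such that
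\[
B_1BB_2=\begin{pmatrix}fI_r&0\\0&0\end{pmatrix}.
\]
Each $B_i$ divides a nonzero scalar matrix. So by Proposition \ref{divisors} it acts on the cochains with corank $O(m^{N-1})$. It follows that $B$ acts with rank at most $rR+O(m^{N-1})$. By the same proposition, for some $t=O(m^{N-1})$,
\[
s_{r(R-t)}(B)\le s_{r(R-t)}(B_1BB_2)\ll m^N .
\]
There remain $O(m^{N-1})$ nonzero elementary divisors. Each of them has valuation $O(m)$ by Theorem \ref{exponent}.
\end{proof}

\section{Proof of the main results}\label{secmain}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{duality} we may assume that $j>d$. Then $H=H^j(X,\cM)$ is finite. Let $P$ be so large that Theorem \ref{generators} holds for all $p>P$. By Theorem \ref{fixed}, the primes $p\le P$ contribute at most $C(P)m^N$ to $\log|H|$. By Theorem \ref{exponent}, only primes $p\le Cm$ divide $|H|$, and the $p$-part of $H$ has exponent at most $p^{Cm/(p-1)}$. For $P<p\le Cm$, Theorem \ref{generators} shows that the $p$-part is generated by $O(m^N/p)$ elements, since $H/pH$ embeds into $H^j(X,\cM/p)$. Therefore
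\[
\log|H|\le C(P)\,m^N+C'm^{N+1}\sum_{p>P}\frac{\log p}{p(p-1)},
\]
where $C'$ is independent of $P$. The series converges. Dividing by $m^{N+1}$ and letting first $m$ and then $P$ tend to infinity proves the first assertion.

If $\lambda$ is regular, then $M_k$ has type $(a,O(k))$ for $k\ge a$, and $\rk M_k\asymp k^N$ by Weyl's dimension formula. This gives \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{product}]
By \cite[Theorem 1.1]{MM}, the groups $H^i(Z,\mathcal N_{2k})$ are finite. The logarithm of their order is asymptotic to $\frac2\pi\vol(Z)k^2$ for $i=2$, and is $O(k\log k)$ otherwise. They are generated by $O(k)$ elements. By Theorems \ref{main} and \ref{exponent}, $R\Gamma(X,\cM_k)$ is the sum of a free module of rank $|\chi(X)|\rk M_k$ in degree $d$ and of shifts of finite groups of order $\exp(o(k\rk M_k))$. In the K\"unneth formula these finite groups contribute $\exp(o(k^2\rk M_k))$. The free module gives the stated limit.
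\end{proof}

\end{document}
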